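# The regularity of the singular locus of energy minimising maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article proves that the singular set of an energy minimising map from an $n$-manifold to $S^2$ is, outside a closed subset of dimension at most $n-4$, a smooth submanifold of codimension three. It is real analytic if the metric is. This determines the regularity of the Hölder continuous singular curves found by Hardt and Lin. The same holds for maps to $S^3$, in codimension four. A version for general targets requires neither integrability nor uniqueness of tangent maps.

**Contents.** 1 Introduction · 2 Non-degenerate singular points · 3 The harmonic map equation with a moving singular locus · 4 The differentiability of the singular locus · 5 The analyticity of the singular locus · A Analytic dependence without surjectivity

## 1 Introduction

In 1982, Schoen and Uhlenbeck proved that an energy minimising map is smooth outside a closed set of codimension at least three [SU82]. This singular set is now known to be rectifiable [Sim95, NV17]. For the target $S^2$, Brezis, Coron, and Lieb showed that $x/|x|$ is, up to $\mathrm O(3)$, the only non-constant homogeneous minimiser on $\mathbb R^3$ [BCL86]. Hardt and Lin deduced that in dimension four the singular set consists of isolated points and Hölder continuous curves [HL90].

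Their theorem leaves open whether these curves are smooth. This is a free boundary problem of codimension three. The present article solves it in every dimension, using an idea from the deformation theory of $\mathbb Z/2\mathbb Z$ harmonic spinors of He, Parker, and Walpuski [HPW26].

Let $(X,g)$ be a smooth Riemannian $n$-manifold, $N$ a closed Riemannian manifold, and $u\colon X\to N$ locally energy minimising. Denote its singular set by $Z$ and its density by $\theta$. The **cylinder** over a smooth map $\phi\colon S^{k-1}\to N$ is
$$\hat\phi\colon\mathbb R^k\times\mathbb R^{n-k}\to N,\qquad \hat\phi(x,y):=\phi(x/|x|).$$
Its **axis** is $\{0\}\times\mathbb R^{n-k}$. Denote by $Z_k\subseteq Z$ the set of points at which some tangent map is such a cylinder, in a suitable orthonormal frame. By dimension reduction, $\dim(Z\setminus Z_3)\le n-4$.

In [HPW26], letting the branching locus move enlarges the domain of the Dirac operator, and the enlarged domain is cut out by an elliptic residue condition. Harmonic maps have the same structure. A Jacobi field of size $O(|x|^{-1})$ along $x/|x|$ formally expands as
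$$|x|^{-1}J_{-1}+J_0+\cdots,$$
where $J_{-1}$ and $J_0$ are conformal vector fields on $S^2$ depending on $y$. Moving $Z$ produces exactly those $J_{-1}$ which lie in the space $\mathfrak t$ of gradient fields, and stationarity forces $J_0\perp\mathfrak t$. This is a Dirichlet condition on the rotations and a Neumann condition on $\mathfrak t$; hence it is elliptic. In [HPW26] ellipticity serves to deform solutions. Here it serves to differentiate a given solution along $Z$.

**Theorem 1.1.** *If $N$ is the round $S^2$ and $n\ge4$, then $Z_3$ is open in $Z$ and is a smooth submanifold of codimension three. If $g$ is real analytic, then so is $Z_3$.*

**Remark 1.2.** The best published result that I know is that $Z_3$ is a topological manifold with Hölder continuous charts. This is due to [HL90] for $n=4$ and to Miśkiewicz [Miś20] in general. Simon's theory of cylindrical tangent cones [Sim93] gives $C^{1,\alpha}$ singular strata for minimal submanifolds, assuming integrability and the absence of gaps. He also announced the $C^{1,\alpha}$ statement for maps to $S^2$; see [Sim96b]. No novelty is claimed for that statement, and it is not used below.

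**Remark 1.3.** Higher regularity is known for several free boundaries of codimension two. See [KPS15, DS15, KRS17] for thin free boundaries and [LPZ26] for branching loci of $\mathbb Z/2\mathbb Z$ harmonic spinors. Mazzeo and Parker [MP26] deform singular sets to construct minimal submanifolds with cylindrical tangent cones. Singular sets of stationary harmonic maps to general targets can be very irregular [JLY26].

There is no non-constant homogeneous minimiser $\mathbb R^3\to S^3$ [SU84], and $x/|x|$ is the only one $\mathbb R^4\to S^3$ up to $\mathrm O(4)$ [Nak06]. In particular, $\dim(Z\setminus Z_4)\le n-5$ if $N=S^3$. For $n=5$ the singular curves are known to be Hölder continuous [LW06].

**Theorem 1.4.** *If $N$ is the round $S^3$ and $n\ge5$, then $Z_4$ is open in $Z$ and is a smooth submanifold of codimension four. If $g$ is real analytic, then so is $Z_4$.*

For general targets, tangent maps may be approached at a logarithmic rate [GW89] or fail to be unique [Whi92]. The proof of differentiability is insensitive to this, because it compares $u$ with its own translates instead of with a tangent map.

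**Theorem 1.5.** *Let $n\ge 4$ and $p_0\in Z_3$. Suppose that:*

1. *some tangent map at $p_0$ is the cylinder over a map $S^2\to N$ which minimises the energy in its homotopy class, and*
2. *$\theta\ge\theta(p_0)$ at $\mathcal H^{n-3}$-almost every point of $Z$ near $p_0$.*

*Then, for every $\kappa\in\mathbb N$, $Z$ is a $C^\kappa$ submanifold of codimension three in a neighbourhood of $p_0$. If $N$ is real analytic or $\dim N=2$, then $Z$ is smooth in a neighbourhood of $p_0$.*

Under related but different hypotheses, [Miś20] obtains Hölder continuous charts.

**Corollary 1.6.** *If $N$ is any closed Riemannian surface, then $Z$ is a smooth submanifold near every point of a dense subset of $Z_3$.*

**Remark 1.7.** The following ingredients are borrowed.

- Moving the singular locus goes back, before [HPW26], to [Tak15, Don21, Par23]. The substitution (3.4) is Alinhac's good unknown [Ali89].
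- The scale-dependent centre in Section 3.3 plays the role of the smoothing extension in [Sun26].
- The estimates are proved by scaling, as in [Sim97].
- Section 5 uses the integrability argument of [AA81] and the parameter trick of [Ang90]; cf. [KRS17, Sun26].

**Preliminaries.** The following facts from [SU82, Luc88, Sim96a] are used freely.

- **(F1)** For a stationary map, $e^{C\rho}\rho^{2-n}\int_{B_\rho(p)}|du|^2$ is non-decreasing in $\rho$. In the Euclidean case $C=0$, and the ratio is constant only for homogeneous maps. A homogeneous stationary map is invariant along every $q$ with $\theta(q)\ge\theta(0)$.
- **(F2)** Minimisers with locally bounded energy, for smoothly converging metrics, subconverge in $W^{1,2}_{\rm loc}$ to a minimiser. The convergence is smooth away from the singular set of the limit, and the density is upper semi-continuous under it.
- **(F3)** Suppose that there is no non-constant homogeneous minimiser $\mathbb R^j\to N$ with $j<k$. This is automatic for $k=3$. Then $\dim(Z\setminus Z_k)\le n-k-1$. Moreover, every homogeneous minimiser which is invariant along an $(n-k)$-plane is the cylinder over a smooth map whose cone $\mathbb R^k\to N$ is minimising.

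## 2 Non-degenerate singular points

This section reduces the above results to a local statement, Theorem 2.6. Fix $k\ge3$ with $m:=n-k\ge1$. Set $S:=S^{k-1}$ and write $x=s\omega$ with $s=|x|$.

### 2.1 Links

Let $\phi\colon S\to N$ be harmonic and non-constant. Denote by $\mathcal J=\mathcal J_\phi$ its Jacobi operator, with the sign of the Hessian of the energy. Jacobi fields along $\hat\phi$ solve
$$s^2\Delta J=\mathcal JJ\quad\text{with}\quad\Delta:=\partial_s^2+\tfrac{k-1}{s}\partial_s+\Delta_y. \tag{2.1}$$
For $a\in\mathbb R^k$ set $a^\top:=a-(a\cdot\omega)\omega$ and
$$t_a:=d\phi(a^\top),\qquad \mathfrak t:=\{t_a:a\in\mathbb R^k\},\qquad a\cdot Qa:=\|t_a\|_{L^2}^2.$$
The symmetric matrix $Q=Q_\phi$ is positive definite, because $t_a=0$ with $a\neq0$ makes $\phi$ constant along the meridians through $a/|a|$. Since $\partial_a\hat\phi=t_a/s$ solves (2.1), $\mathcal Jt_a=(3-k)t_a$. Hence $\mathcal J$ preserves $\mathfrak t^\perp$.

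Embed $N$ isometrically in a Euclidean space, analytically if $N$ is analytic. For a map $U$ from $S$ to that space set
$$b(U):=\int_S|dU|^2\,\omega\in\mathbb R^k.$$
Integration by parts shows that, for $W\in\Gamma(\phi^*TN)$,
$$a\cdot d_\phi b(W)=-2\langle t_a,W\rangle_{L^2}. \tag{2.2}$$

**Definition 2.3.** A **link** is a non-constant harmonic map $\phi\colon S\to N$ with $b(\phi)=0$. It is **admissible** if $\mathcal J\ge0$ on $\mathfrak t^\perp$. A compact set $\mathcal K\subseteq C^\infty(S,N)$ of links is **integrable** if it is a closed finite-dimensional submanifold with $T_\phi\mathcal K=\ker\mathcal J\cap\mathfrak t^\perp$ for every $\phi\in\mathcal K$.

If $\hat\phi$ is stationary, then $b(\phi)=0$; see Section 3.1.

**Example 2.4.** A link which minimises the energy in its homotopy class is admissible.

For $N=S$, the set $\mathcal K=\mathrm O(k)$ consists of admissible links and is integrable. Indeed, the Jacobi operator of the identity is the Hodge Laplacian minus $2(k-2)$. On divergence-free fields it is non-negative and its kernel consists of the Killing fields. On gradient fields its eigenvalues are $j(j+k-2)-2(k-2)$. These are positive for $j\ge2$, and $j=1$ corresponds to $\mathfrak t$.

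### 2.2 The local regularity theorem

**Definition 2.5.** Let $u$ be a stationary harmonic map with singular set $Z$, and $p_0\in Z$. Fix coordinates in which $g_{p_0}$ is Euclidean. Let $\mathcal K$ be a compact $\mathrm O(k)$-invariant set of admissible links. The point $p_0$ is **non-degenerate of type $\mathcal K$** if the following holds. For all sequences $Z\ni p_i\to p_0$ and $\rho_i\to0$, after passing to a subsequence and rotating:

1. $(Z-p_i)/\rho_i$ converges to the axis in the local Hausdorff topology, and
2. $u(p_i+\rho_i\,\cdot)$ converges in $C^\infty_{\rm loc}$ away from the axis to $\hat\phi$, for some $\phi\in\mathcal K$.

**Theorem 2.6.** *Let $p_0$ be non-degenerate of type $\mathcal K$.*

1. *For every $\kappa\in\mathbb N$, $Z$ is an $m$-dimensional $C^\kappa$ submanifold near $p_0$. Every tangent map at a point $p\in Z$ near $p_0$ is a cylinder, and its link approaches $\mathcal K$ as $p\to p_0$.*
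2. *If $\mathcal K$ is integrable and $g$ and $N$ are real analytic, then $Z$ is real analytic near $p_0$.*

The hypothesis is verified by a compactness argument of the kind used in [HL90, Miś20].

**Proposition 2.7.** *Let $u$ be locally energy minimising and $k$ as in (F3). Suppose that $\hat\phi_0$ is a tangent map at $p_0$, that $\phi_0\colon S\to N$ is not null-homotopic, and that $\theta\ge\theta(p_0)$ at $\mathcal H^m$-almost every point of $Z$ near $p_0$. Then conditions (1) and (2) in Definition 2.5 hold for a compact set $\mathcal K$ of links. Every $\phi\in\mathcal K$ has a minimising cone, has the same energy as $\phi_0$, and is homotopic to $\phi_0$ up to $\mathrm O(k)$.*

*Proof.* Set $Z^+:=\{\theta\ge\theta(p_0)\}$, a closed subset of $Z$. Denote by $\mathcal C$ the set of limits of $u(p_i+\rho_i\,\cdot)$ with $Z^+\ni p_i\to p_0$ and $\rho_i\to0$, together with their rotations. By (F1) and (F2), $\mathcal C$ is compact and consists of homogeneous minimisers of density $\theta(p_0)$. Each of them is invariant along every limit point of the corresponding rescalings of $Z^+$.

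Denote by $\mathcal C_0\subseteq\mathcal C$ the subset of rotated cylinders over maps homotopic to $\phi_0$. It is closed by (F2) and (F3).

It is also open. Let $v\in\mathcal C$ be close to $\hat\phi\in\mathcal C_0$. The rescalings of $u$ which converge to $v$ are eventually uniformly close to $\hat\phi$ on $\{|x|=1,|y|\le1\}$. Therefore every disc $\{|x|<1\}\times\{y\}$ with $|y|\le1$ contains a singular point. By hypothesis, almost every such disc meets the rescaling of $Z^+$. Since $Z^+$ is closed, every disc does. Hence $v$ is invariant along an $m$-plane, and $v\in\mathcal C_0$. This argument also shows that the rescalings of $Z^+$ converge to the whole axis of $v$.

For $p\in Z^+$ near $p_0$ and small $\rho_0$, the path $(0,\rho_0]\ni\rho\mapsto u(p+\rho\,\cdot)$ stays close to $\mathcal C$. For suitable $\rho_0$ its endpoint is close to $\mathcal C_0$. Since $\mathcal C_0$ and $\mathcal C\setminus\mathcal C_0$ are disjoint compact sets, the whole path stays close to $\mathcal C_0$. Thus $\mathcal C=\mathcal C_0$.

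It remains to show that $Z=Z^+$ near $p_0$. Otherwise there are $q_i\in Z\setminus Z^+$ converging to $p_0$. Rescale at a nearest point $p_i\in Z^+$ by $\rho_i:=|q_i-p_i|$. The rescaled $q_i$ converge to a point off the axis, which contradicts (F2). ∎

*Proof of Theorems 1.1 and 1.4 assuming Theorem 2.6.* Here $N=S$ with $k=3$ or $k=4$. By the classification results quoted in Section 1, the link of every non-constant minimising cylinder lies in $\mathrm O(k)$. Hence $\theta$ is constant on $Z_k$, and $Z\setminus Z_k$ is $\mathcal H^m$-null by (F3). By Proposition 2.7 and Example 2.4, every point of $Z_k$ is non-degenerate of the integrable type $\mathrm O(k)$. Theorem 2.6 gives all the assertions. ∎

*Proof of Theorem 1.5 and Corollary 1.6 assuming Theorem 2.6.* The link at $p_0$ is non-constant and minimising in its class, so it is not null-homotopic. The links provided by Proposition 2.7 also minimise the energy in their classes. They are therefore admissible, and Theorem 2.6 (1) applies.

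If $N$ is analytic, then harmonic maps near $\mathcal K$ have the same energy as those in $\mathcal K$, by the Łojasiewicz–Simon inequality [Sim83]. If $\dim N=2$, then non-constant harmonic spheres lift to holomorphic or anti-holomorphic maps to the universal cover. They minimise the energy in their classes, and their energies form a discrete set. In both cases $\theta$ is constant on $Z$ near $p_0$, and the hypotheses of Theorem 1.5 hold at every nearby point of $Z$. Hence $Z$ is smooth near $p_0$.

If $\dim N=2$, then every open set which meets $Z_3$ contains a point of $Z_3$ of least density within that set. Theorem 1.5 applies at this point. ∎

## 3 The harmonic map equation with a moving singular locus

This section rewrites the harmonic map equation as a system on a half-space in which the position of $Z$ is one of the unknowns.

### 3.1 The equations

Set
$$H:=\{(s,y):s>0\},\qquad H_\lambda:=\{0<s\le\lambda,\ |y|\le\lambda\},\qquad \nabla:=(\partial_s,\partial_y),\qquad \mathbf D:=(s\nabla,\nabla_\omega).$$
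The norms $C^{\ell,1/2}$ on $H\times S$ refer to the scale-invariant metric $s^{-2}(ds^2+dy^2)+g_S$.

Let $c\colon H_2\to\mathbb R^n$ be smooth with $|\nabla c|\le\frac12$. Except in Section 5.3, $c$ takes values in $\mathbb R^k$. Set
$$F(s,\omega,y):=(s\omega,y)+c(s,y),\qquad U:=u\circ F,\qquad\gamma:=(g\circ F,\ \partial g\circ F).$$
Write $\tau(u)=\Delta_gu+\mathrm{II}(u)(du,du)$, with $\mathrm{II}$ extended to a neighbourhood of $N$ by means of the nearest point projection $\pi_N$. Set
$$\mathbf T:=s^2\,\tau(u)\circ F\qquad\text{and}\qquad\mathbf N:=U-\pi_N(U).$$
By the chain rule, $\mathbf T$ is a smooth function of $s\ge0$, $\omega$, $\gamma$, and the **jet**
$$(\nabla c,\ s\nabla^2c,\ U,\ \mathbf DU,\ \mathbf D^2U).$$

The energy of $u$ on the image of $F$ is $\int s^{k-3}\mathcal L\,ds\,dy$. Here $\mathcal L$ is the integral over $S$ of a smooth function of $\omega$, $g\circ F$, $\nabla c$, and $\mathbf DU$. For $Y\colon H\to\mathbb R^k$ define the **flux** $P=(P^s,P^1,\dots,P^m)$ and the **source** $R$ by
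$$\tfrac{d}{dt}\big|_{t=0}\mathcal L(c+tY,U)=P\cdot\nabla Y+R\cdot Y.$$
Both are integrals over $S$ of smooth functions of $\omega$, $\gamma$, $\nabla c$, and $\mathbf DU$. The source is linear in $\partial g\circ F$.

A pair $(P,R)$ is **conserved** on $H_\lambda$ if
$$\int s^{k-3}\,(P\cdot\nabla Y+R\cdot Y)\,ds\,dy=0 \tag{3.1}$$
for every $Y$ which is smooth up to $s=0$ and vanishes near $s=\lambda$ and $|y|=\lambda$. It is essential that $Y$ need not vanish at $s=0$.

**Proposition 3.2.** *If $u$ is stationary and smooth on the image of $F$, then $\mathbf T=0$, $\mathbf N=0$, and $(P,R)$ is conserved. If $c$ is defined only for $s\ge\sigma$, then the integral in (3.1) over $\{s\ge\sigma\}$ is $O(\sigma)$. The constant depends only on $Y$ and on bounds for $g$ and the energy ratios of $u$.*

*Proof.* Extend $c$ and $Y$ to $s\le\sigma$ by their values at $s=\sigma$. Then $F$ is bi-Lipschitz. Replacing $c$ by $c+tY$ while keeping $U$ fixed is an inner variation of $u$ by a Lipschitz vector field, so the first variation of the energy vanishes. The tube $F(\{s\le\sigma\})$ is covered by $O(\sigma^{-m})$ balls of radius $\sigma$. By (F1) it contributes $O(\sigma^{n-2-m})=O(\sigma^{k-2})$. ∎

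Suppose that $g$ is Euclidean and $U$ depends only on $\omega$. Then $\det dF=1+\omega\cdot\partial_sc$. For $a\in\mathbb R^k$,
$$s\,\partial_au=dU\Big(a^\top-\frac{\omega\cdot a}{1+\omega\cdot\partial_sc}(\partial_sc)^\top\Big)\qquad\text{and}\qquad\partial_{y_j}u=-du(\partial_jc).$$
Therefore, with $Q_U$ defined as in Section 2.1,
$$\mathcal L=\int_S|dU|^2+b(U)\cdot\partial_sc+\nabla c\cdot Q_U\nabla c+O(|\nabla c|^3). \tag{3.3}$$
In particular, $\hat\phi$ has flux $(b(\phi),0,\dots,0)$, and (3.1) forces $b(\phi)=0$.

### 3.2 The residue condition

Denote by $\dot{\mathbf T},\dot{\mathbf N},\dot b,\dot P,\dot R$ the linearisations with respect to $(c,U)$ in the direction $(V,W)$, with $\gamma$ held fixed. They are unchanged if a constant is added to $V$. Set
$$|V,W|:=|\nabla V|+\sup_S\big(|W|+|\mathbf DW|\big),$$
a function of $(s,y)$.

The variation of $u=U\circ F^{-1}$ is
$$J:=W-du(V). \tag{3.4}$$
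This is the counterpart of the map $\Theta_K$ in [HPW26, §4.3.1]. If $\tau(u)=0$, then $\dot{\mathbf T}(V,W)$ is $s^2$ times the linearisation of $\tau$ applied to $J$, up to a term of order zero in $V$ which vanishes for constant $g$.

The **model system** is the linearisation at the Euclidean metric, $c=0$, and $U=\phi$. By (2.1) and (2.2), the equations $\dot{\mathbf T}=\dot{\mathbf N}=\dot b=0$ then say that
$$W(s,y)\in\mathfrak t^\perp\subseteq\Gamma(\phi^*TN)\qquad\text{and}\qquad(s^2\Delta-\mathcal J)(W-t_V/s)=0. \tag{3.5}$$
The ellipticity of the residue condition is used in the following form.

**Proposition 3.6.** *Let $\phi$ be an admissible link and $\delta\in(0,1)$. Let $(V,W)$ be a $C^2$ solution of (3.5) on $H$ such that $(\dot P(V,W),0)$ is conserved and $|V,W|\lesssim s^{-\delta}$. Then $W=0$ and $V$ is constant.*

*Proof.* Projecting (3.5) to $\mathfrak t^\perp$ gives $s^2\Delta W=\mathcal JW$. By admissibility, $\|W\|_{L^2(S)}$ is subharmonic on $\mathbb R^k\times\mathbb R^m$ away from the axis. It is subharmonic across the axis too, because cutting off at $s=\epsilon$ produces an error $O(\epsilon^{k-2-\delta})$. Its average over a ball of large radius $r$ is $O(r^{-\delta})$. Hence $W=0$.

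By (3.3), $\dot P(V,0)=2Q\nabla V$. Regard $V$ as a function on $\mathbb R^{k-2}\times\mathbb R^m$ which is radial in the first factor. For $k=3$ this is the even reflection. By (3.1), $V$ is weakly harmonic. The mean value property on large balls gives $\nabla V=0$. ∎

### 3.3 Balanced coordinates

From now on $u$, $p_0$, and $\mathcal K$ are as in Theorem 2.6. Pairs $(p,\rho)\in Z\times(0,\infty)$ are taken close to $(p_0,0)$. The symbol $o(1)$ denotes a quantity which tends to zero as $(p,\rho)\to(p_0,0)$, uniformly in $(s,\omega,y)$.

Set $A(p,\rho):=\{q:|q-p|<10\rho,\ \operatorname{dist}(q,Z)>\rho/10\}$. Define the **tilt** by
$$e(p,\rho):=\min_\Pi\ \sup_{A(p,\rho)}\rho\,\big|du|_\Pi\big|,$$
where $\Pi$ ranges over linear $m$-planes. Choose a minimiser $\Pi(p,\rho)$.

By Definition 2.5, $e(p,\rho)=o(1)$. Since $Q_\phi$ is uniformly positive on $\mathcal K$, $\Pi(p,\rho)$ converges to the axis along every sequence as in Definition 2.5. If $|p'-p|\le\rho$ and $\rho/2\le\rho'\le\rho$, then
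$$|\Pi(p,\rho)-\Pi(p',\rho')|\lesssim e(p,\rho)+e(p',\rho'). \tag{3.7}$$
Indeed, $A(p,\rho)\cap A(p',\rho')$ contains a normal sphere of radius $\rho$, on which $\rho\sup|du(\xi)|\gtrsim|\xi|$ for $\xi\perp\Pi(p,\rho)$.

Affine coordinates are **adapted to $(p,\rho)$** if their origin is $p$, $\rho^{-2}g_p$ is Euclidean, and their axis is $o(1)$-close to $\Pi(p,\rho)$. In these coordinates $g$ stands for $\rho^{-2}g$. Its derivatives are $O(\rho)$.

**Proposition 3.8.** *Work in adapted coordinates. Let $\sigma=\sigma(p,\rho)\in[0,\frac12]$ be such that $\Pi(p',\rho')$ is $o(1)$-close to the axis whenever $|p'-p|\le10\rho$ and $\sigma\rho\le\rho'\le10\rho$. There is a smooth map $c\colon H_2\cap\{s\ge\sigma\}\to\mathbb R^k$ with $b(U)=0$ such that for every $(s,y)$ there are $p'\in Z$ and $\phi\in\mathcal K$ with the following properties, for every $\ell$:*

1. *$|p'-(c(s,y),y)|=o(1)\,s$;*
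2. *$|\mathbf D^\ell\nabla c|+|\mathbf D^\ell(U-\phi)|=o(1)$ at $(s,y)$;*
3. *$|\mathbf D^\ell\nabla\partial_yc|+|\mathbf D^\ell\partial_yU|\lesssim_\ell s^{-1}\big(e(p',s\rho)+s\rho\big)$ at $(s,y)$.*

*If $\sigma=0$, then $Z\cap\{|x|\le2,|y|\le2\}$ is the graph of $c(0,\cdot)$.*

*Proof.* Around each of its points and at each scale $s\in[\sigma,10]$, $Z$ is $o(1)s$-close to a translate of the axis. Descending through dyadic scales produces, for every $(s,y)$, a point $p'=(x',y')\in Z$ with $|y'-y|=o(1)s$. Now take two points of $Z$ whose $y$-components differ by $O(s)$. Flatness at the larger of $s$ and their distance shows that their $x$-components differ by $o(1)s$.

Near $a=0$, the map $a\mapsto b\big(u(x'+sa+s\,\cdot\,,y)\big)$ is $C^\infty$-close to $a\mapsto b(\hat\phi(a+\cdot))$ for some $\phi\in\mathcal K$. The latter vanishes at $0$, with derivative $-2Q$ by (2.2). Hence the former has a unique small zero $a=o(1)$. Set $c(s,y):=x'+sa$. By the previous paragraph, this does not depend on $p'$. The implicit function theorem gives smoothness, (1), and (2). The final assertion follows by letting $s\to0$.

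To prove (3), let $\xi=(a_j,e_j)\in\Pi(p',s\rho)$, where $e_j$ is the $j$-th basis vector of $\mathbb R^m$. Differentiating $\tau(u)=0$ shows that $du(\xi)$ solves a linear elliptic system with inhomogeneous term $O(\rho s^{-2})$. By interior estimates, $s\,du(\xi)$ and all its derivatives at scale $s$ are $O(e(p',s\rho)+s\rho)$ near $F(s,S,y)$. Moreover,
$$\partial_jU=du(\xi)+du(\partial_jc-a_j)\qquad\text{and}\qquad\dot b(\partial_jU)=0. \tag{3.9}$$
The map $a\mapsto\dot b(s\,du(a))$ is uniformly invertible. Therefore $\partial_jc-a_j$, $s\,\partial_jU$, and their $\mathbf D$-derivatives obey the same bound. ∎

## 4 The differentiability of the singular locus

This section proves Theorem 2.6 (1).

### 4.1 Decay of the tilt

A priori the planes $\Pi(p,\rho)$ might keep turning as $\rho\to0$, so $Z$ need not be a graph. However, they turn slowly enough for balanced coordinates to exist outside a tube of negligible energy.

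**Proposition 4.1.** *For every $\beta\in(0,1)$ and all $(p,\rho)$ sufficiently close to $(p_0,0)$,*
$$e(p,\rho)\lesssim_\beta\rho^\beta.$$

*Proof.* Fix $\delta\in(0,1-\beta)$.

**Step 1.** *Comparison with a translate.*

Set
$$E:=\max\Big\{\rho^\beta,\ \sup\{e(p',\rho'):|p'-p|\le10\rho,\ \rho'\le10\rho\}\Big\}=o(1)\qquad\text{and}\qquad\sigma:=E^{3/\delta}.$$
Choose adapted coordinates with axis $\Pi(p,\rho)$. By (3.7), the planes in Proposition 3.8 differ from the axis by $O(E\,|\log\sigma|)=o(1)$. Thus that proposition applies, and
$$|\partial_yc,\partial_yU|\lesssim E/s\qquad\text{and}\qquad|\partial_y^2c,\partial_y^2U|\lesssim E/s^2. \tag{4.2}$$
Fix $j$ and set $(c',U')(s,y):=(c,U)(s,y+Ee_j)$. Define
$$D:=|c'-c,\,U'-U|,\qquad d:=1-\max\{s,|y|\},\qquad M:=\max_{H_1\cap\{s\ge\sigma\}}s^\delta d^2D.$$

**Step 2.** *$M\lesssim E^2$.*

Otherwise $M/E^2\to\infty$ along a sequence $(p,\rho)\to(p_0,0)$, whose index is suppressed. Let the maximum be attained at $z_*=(s_*,y_*)$ and set $\eta:=D(z_*)$.

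By (4.2), $D\lesssim E^2/s$; hence $s_*/d(z_*)\to0$. Since $D\lesssim1$, $s_*^\delta\gtrsim E^2$; hence $\sigma/s_*\to0$. Eventually $\eta\ge E^2s_*^{-\delta}$, and so
$$\frac{\sigma}{s_*\eta}\le\frac{\sigma^\delta}{E^2}=E\to0\qquad\text{and}\qquad\frac{\rho E}{\eta}\le\frac\rho E\to0. \tag{4.3}$$
Furthermore, $\eta\to0$. Indeed, maximality gives $D(2s_*,y_*)\le(2^{-\delta}+o(1))\eta$, whereas Proposition 3.8 (2) gives $D(2s_*,y_*)\ge\eta-o(1)$.

Rescale both pairs by $s_*$ about $(0,y_*)$, and subtract constants so that $c(1,0)=c'(1,0)=0$. They now solve the equations for two metrics which converge to the Euclidean one. These metrics differ by $O(\rho E)=o(\eta)$ in $C^\infty_{\rm loc}$. After passing to a subsequence, both pairs converge in $C^\infty_{\rm loc}(H\times S)$ to the same $(0,\phi)$ with $\phi\in\mathcal K$. The normalised difference
$$(V,W):=\eta^{-1}(c'-c,\,U'-U)$$
satisfies $|V,W|(1,0)=1$. On bounded subsets of $\{s\ge\sigma/s_*\}$ it satisfies $|V,W|\le(1+o(1))s^{-\delta}$, and hence $V$ is bounded there.

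The maps $U\circ F^{-1}$ and $U'\circ F'^{-1}$ are harmonic and differ by $O(\eta)$ in $C^0_{\rm loc}$ away from the axis. Their difference solves a linear elliptic system, so it is $O(\eta)$ in $C^\infty_{\rm loc}$. The centres $c$ and $c'$ are obtained from these maps by solving $b=0$, whose derivative is uniformly invertible. Hence $(V,W)$ is bounded in $C^\infty_{\rm loc}$. A subsequence converges to a solution of (3.5) with $|V,W|(1,0)=1$ and $|V,W|\le s^{-\delta}$.

Apply Proposition 3.2 to both pairs, subtract, and divide by $\eta$. The error is $O(\sigma/(s_*\eta))$, which tends to zero by (4.3). Since $P$ and $R$ are Lipschitz functions of their arguments on the relevant compact set,
$$|P'-P|\lesssim\eta s^{-\delta}\qquad\text{and}\qquad|R'-R|=o(1)\,\eta s^{-\delta}.$$
By dominated convergence, $(\dot P(V,W),0)$ is conserved in the limit. This contradicts Proposition 3.6.

**Step 3.** *Iteration.*

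Let $\vartheta\in(0,\frac1{40})$. By Step 2 and (4.2),
$$|\partial_jc,\partial_jU|\lesssim\vartheta^{-\delta}E+\vartheta^{-2}E^2\qquad\text{on}\quad\{\vartheta/20\le s\le20\vartheta,\ |y|\le20\vartheta\}.$$
For $(p,\rho)$ close to $(p_0,0)$, the image of this region under $F$ contains $A(p,\vartheta\rho)$. Apply the first identity in (3.9) to $\xi=(\partial_jc(\vartheta,0),e_j)$. This gives
$$e(p,\vartheta\rho)\lesssim\vartheta^{1-\delta}E+\vartheta^{-1}E^2.$$
Choosing first $\vartheta$ and then the neighbourhood of $(p_0,0)$ yields $e(p,\vartheta\rho)\le(\vartheta/10)^\beta E$.

Denote by $\bar e(r,\rho)$ the larger of $\rho^\beta$ and the supremum of $e(p,\rho')$ over $|p-p_0|\le r$ and $\rho'\le\rho$. The above shows that
$$\bar e(r-10\rho,\vartheta\rho)\le(\vartheta/10)^\beta\,\bar e(r,10\rho).$$
The losses in $r$ form a geometric series, so iteration proves the assertion. ∎

By (3.7), $\Pi(p,\rho)$ converges as $\rho\to0$ to a plane $\Pi(p)$ which is Hölder continuous in $p$. Therefore Proposition 3.8 applies with $\sigma=0$, and
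$$|\mathbf D^\ell\nabla\partial_yc|+|\mathbf D^\ell\partial_yU|\lesssim_{\beta,\ell}\rho^\beta s^{\beta-1}. \tag{4.4}$$
Consequently $Z$ is a $C^{1,\beta}$ graph near $p_0$, and $T_pZ=\Pi(p)$ by (3.9). The tangent maps at $p$ are invariant along $\Pi(p)$. Their links are close to $\mathcal K$ by Definition 2.5. From now on the axis of adapted coordinates is $T_pZ$.

### 4.2 The linear estimate

Take $p=p_0$. Given $f=(f_1,\dots,f_5)$, consider on $H_1$ the system
$$\dot{\mathbf T}=f_1,\qquad\dot{\mathbf N}=f_2,\qquad\dot b=f_3,\qquad(\dot P-f_4,\ \dot R-f_5)\ \text{is conserved}. \tag{4.5}$$
Set
$$\|f\|_\delta:=\|s^\delta f_1\|_{C^{0,1/2}}+\|s^\delta f_3\|_{C^{2,1/2}}+\|s^\delta(f_2,f_4,f_5)\|_{C^0}.$$

**Proposition 4.6.** *Let $\delta\in(0,1)$ and let $\rho$ be sufficiently small. Let $(V,W)\in C^{2,1/2}_{\rm loc}$ solve (4.5), with $\sup s^\delta|V,W|<\infty$ and $\|f\|_\delta\le\Lambda$. Suppose either that $|V,W|\le\Lambda s^{-2}$ or that $(V,W)$ vanishes outside $H_{1/2}$. Then, on $H_{1/2}$,*
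$$\|s^\delta\nabla V\|_{C^{1,1/2}}+\|s^\delta W\|_{C^{2,1/2}}\lesssim_\delta\Lambda.$$

*Proof.* The system has interior estimates. Rescale a small box around $(s,y)$ to unit size and normalise $V$ to vanish at its centre. The field $J$ in (3.4) solves an elliptic system whose right-hand side is $f_1$ plus a smooth multiple of $V$. Hence $\|J\|_{C^{2,1/2}}$ is controlled by $f_1$ and $\sup|V,W|$. Moreover,
$$\dot b(du(V))=f_3-\dot b(J).$$
After integration by parts on $S$, $\dot b(J)$ involves no derivatives of $J$. This controls $V$, and then $W$, in $C^{2,1/2}$. Higher derivatives are estimated in the same way.

It therefore suffices to prove that $M:=\sup s^\delta d^2|V,W|\lesssim\Lambda$, with $d$ as above. Otherwise there is a sequence with $\rho\to0$ and $M/\Lambda\to\infty$. Choose $z_*=(s_*,y_*)$ at which $s^\delta d^2|V,W|\ge M/2$. In the first case of the hypothesis, $s_*/d(z_*)\to0$. In the second case, $d\ge\frac12$ on the support, and $(V,W)$ extends by zero.

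Rescale by $s_*$ about $(0,y_*)$, divide by $|V,W|(z_*)$, and subtract a constant from $V$. On bounded sets $|V,W|\lesssim s^{-\delta}$, the norm $\|f\|_\delta$ tends to zero, and $(c,U)$ subconverges to some $(0,\phi)$. By the interior estimates and dominated convergence, a subsequence converges in $C^2_{\rm loc}$ to a solution as in Proposition 3.6 with $|V,W|(1,0)=1$. This is a contradiction. ∎

### 4.3 Higher derivatives

*Proof of Theorem 2.6 (1).* It remains to prove $C^\kappa$ regularity. Set $\delta:=1/(\kappa+1)$ and $p=p_0$. The claim is that, for small $\rho$ and every multi-index $I$ with $1\le|I|\le\kappa$,
$$|\mathbf D^\ell\nabla\partial_y^Ic|+|\mathbf D^\ell\partial_y^IU|\lesssim_{I,\ell}s^{-|I|\delta}\qquad\text{on }H_2. \tag{4.7}$$
For $|I|=1$ this is (4.4) with $\beta=1-\delta$.

Suppose that (4.7) holds up to order $j-1$, where $2\le j\le\kappa$, and let $|I|=j-1$. Apply $\partial_y^I$ to $\mathbf T=\mathbf N=b=0$ and to (3.1). The latter is legitimate because the $y$-derivatives of $(P,R)$ up to this order are integrable. Then take a difference quotient of step $h$ in a $y$-direction.

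The difference quotient $(V,W)$ of $\partial_y^I(c,U)$ solves (4.5). Each term of $f$ is a bounded coefficient times a product of $y$-derivatives, possibly translated or averaged in $y$, of total order at most $j$. The factors are of two kinds.

- Derivatives of the jet of order $i\le j-1$. These are $O(s^{-i\delta})$ by (4.7).
- Derivatives of $\gamma$ of order $i\le j$. These are $O(s^{-i\delta})$ too, because $\partial_y^ic$ is a component of $\nabla\partial_y^{i-1}c$.

The same holds for their $\mathbf D$-derivatives. Hence $\|f\|_{j\delta}\lesssim1$, uniformly in $h$.

By (4.7), $\sup s^{j\delta}|V,W|$ is finite for each $h$, and $|V,W|\lesssim s^{-1-(j-1)\delta}\le s^{-2}$ uniformly in $h$. Proposition 4.6 with exponent $j\delta$ gives $|V,W|\lesssim s^{-j\delta}$ on $H_{1/2}$. Let $h\to0$, apply the interior estimates, and decrease $\rho$. This proves (4.7) for order $j$.

Since $\kappa\delta<1$, $\partial_y^Ic$ converges uniformly as $s\to0$ for $|I|\le\kappa$. Therefore $c(0,\cdot)$ is $C^\kappa$. ∎

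## 5 The analyticity of the singular locus

This section proves Theorem 2.6 (2), whose hypotheses are assumed throughout. Integrability makes it possible to replace the weights $s^{-\delta}$, which deteriorate under multiplication, by a Banach algebra.

### 5.1 The rate of convergence

**Proposition 5.1.** *There is an $\alpha\in(0,\frac12)$ such that, in coordinates adapted to $(p_0,\rho)$,*
$$|\mathbf D^\ell\nabla^2c|+|\mathbf D^\ell\nabla U|\lesssim_\ell\rho^\alpha s^{\alpha-1}.$$

*Proof.* First use coordinates adapted to $(p,\rho)$, restrict to $y=0$, and write $s=e^{-t}$. By (4.4) with $\beta=\frac12$, and since $\partial_yc(0,0)=0$, all terms in $\mathbf T$ and $P^s$ which involve $y$-derivatives are $O(s^{1/2})$. So are those due to $g$ not being Euclidean. The same holds for their $\mathbf D$-derivatives. By (3.1),
$$\partial_s(s^{k-3}P^s)=s^{k-3}\Big(R-\sum_j\partial_jP^j\Big)=O(s^{k-7/2}),$$
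and $s^{k-3}P^s$ vanishes at $s=0$. Hence $P^s=O(s^{1/2})$. Thus $(c,U)(\cdot,0)$ solves the Euclidean, $y$-independent equations
$$\mathbf T=\mathbf N=b=P^s=0$$
up to errors $O(e^{-t/2})$. Every $(0,\phi)$ with $\phi\in\mathcal K$ solves them exactly. Set
$$\mu(t):=\min_{\phi\in\mathcal K}\ \sup_{|t'-t|\le1}|c,U-\phi|(e^{-t'},0),$$
where $y$-derivatives are omitted. There is an $L$ such that, if $|p-p_0|+\rho\le1/L$ and $t\ge2L$, then
$$\mu(t)\le\tfrac12\sup_{|t'-t|\le L}\mu(t')+Le^{-t/2}. \tag{5.2}$$

Suppose not, and take a sequence of counterexamples with $L\to\infty$. Set $\eta:=\mu(t)=o(1)$ and let $\phi_*$ attain the minimum. Minimisers at neighbouring times differ by $O(\eta)$. Hence $|c,U-\phi_*|\lesssim\eta(1+|t'-t|)$ for $|t'-t|\le L$. On bounded intervals around $t$ the errors are $o(\eta)$.

Rescale by $e^{-t}$ and divide the difference by $\eta$. The interior estimates used in Step 2 of Proposition 4.1 produce a limit $(V,W)$ at some $\phi\in\mathcal K$. It is a $y$-independent solution of (3.5) with $\dot P^s=0$, and $W$ grows at most linearly in $t'$. Since
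$$\partial_{t'}^2W-(k-2)\,\partial_{t'}W=\mathcal JW$$
and $\mathcal J\ge0$ on $\mathfrak t^\perp$, $W$ is a constant element of $\ker\mathcal J\cap\mathfrak t^\perp=T_\phi\mathcal K$. By (3.3), $0=\dot P^s=2Q\,\partial_sV$. Replacing $\phi_*$ by an element $\phi_*+\eta W+o(\eta)$ of $\mathcal K$ gives $\mu(t)=o(\eta)$. This contradiction proves (5.2).

Since $\mu$ is bounded, (5.2) implies that it decays exponentially, uniformly in $p$. Together with (4.4), this gives an $\alpha'>0$ such that
$$|du_q(q-p)|\lesssim r^{\alpha'}\qquad\text{for }q\in A(p,r)$$
and all $(p,r)$ close to $(p_0,0)$.

Now return to coordinates adapted to $(p_0,\rho)$. Near $F(s,S,y)$, $u$ differs by $O((\rho s)^{\alpha'})$ from its dilation by $\lambda\in[1,2]$ about $(c(0,y),y)\in Z$. All derivatives at scale $s$ are bounded. By interpolation, the difference is $O((\rho s)^{\alpha'/2})$ in every $C^\ell$. The construction of $c$ commutes with dilations. Hence the values of $(\nabla c,U)$ at $(s,y)$ and at $(\lambda s,y)$ differ by $O((\rho s)^{\alpha'/2})$. Interpolating again bounds $\mathbf D^\ell s\partial_s(\nabla c,U)$ by a fixed positive power of $\rho s$. The $y$-derivatives are bounded by (4.4). ∎

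### 5.2 The model estimate in a Banach algebra

Set $\phi:=\lim_{s\to0}U(s,\cdot,0)\in\mathcal K$. Fix $\delta\in(1-\alpha,1)$ such that $(1-\delta)(k-1-\delta)$ is not an eigenvalue of $\mathcal J_\phi$. Denote by $\mathcal A^\ell$ the Banach algebra of functions on $H_1\times S$ with norm
$$\|q\|_{\mathcal A^\ell}:=\|q\|_{C^{\ell,1/2}}+\|s^\delta\nabla q\|_{C^{\ell,1/2}}.$$
Denote by $\mathbf X$ the space of pairs $(V,W)$ which vanish outside $H_{1/2}$, with norm $\|\nabla V\|_{\mathcal A^1}+\|W\|_{\mathcal A^2}$. Denote by $\mathbf Y$ the space of
$$f\in\mathcal A^0\times\mathcal A^2\times\mathcal A^2\times\mathcal A^1\times\mathcal A^1$$
as in (4.5), modulo the closed subspace of conserved pairs $(f_4,f_5)$.

**Proposition 5.3.** *For the model system at $\phi$,*
$$\|(V,W)\|_{\mathbf X}\lesssim\|(\dot{\mathbf T},\dot{\mathbf N},\dot b,\dot P,\dot R)(V,W)\|_{\mathbf Y}.$$

*Proof.* Suppose that (4.5) holds with a representative $f$ of norm at most one. The components of $W$ normal to $N$ and along $\mathfrak t$ are controlled in $\mathcal A^2$ by $f_2$ and $f_3$. Subtracting them changes $f$ by a bounded amount. Thus $W\in\mathfrak t^\perp$ without loss of generality, and
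$$(s^2\Delta-\mathcal J)W=f^\perp,$$
where $f^\perp$ is the projection of $f_1$ to $\mathfrak t^\perp$.

The pair $\partial_y(V,W)$ solves the model system with data $\partial_yf$. Proposition 4.6, applied to $u=\hat\phi$, bounds $s^\delta\nabla\partial_yV$ in $C^{1,1/2}$ and $s^\delta\partial_yW$ in $C^{2,1/2}$.

For fixed $y$, the section $W':=s\partial_sW$ solves
$$\big((s\partial_s)^2+(k-2)s\partial_s-\mathcal J\big)W'=s\partial_s\big(f^\perp-s^2\Delta_yW\big)=O(s^{1-\delta}).$$
This is a translation-invariant elliptic equation in $\log s$. The rate $1-\delta$ is not an indicial root, and $s^{\delta-1}W'$ is bounded a priori. Separation of variables gives $\|W'\|_{L^2(S)}\lesssim s^{1-\delta}$. Interior Schauder estimates for
$$(s^2\Delta-\mathcal J)W'=s\partial_sf^\perp-2s^2\Delta_yW$$
then bound $s^\delta\partial_sW$ in $C^{2,1/2}$. Integrating from $s=\frac12$ bounds $W$ in $\mathcal A^2$.

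Finally, set
$$G:=\dot P(V,W)-f_4=2Q\nabla V+\big(\dot P(0,W)-f_4\big).$$
The bracket is bounded in $\mathcal A^1$. By (3.1),
$$\partial_s(s^{k-3}G^s)=-s^{k-3}\Big(f_5+\sum_j\partial_jG^j\Big)=O(s^{k-3-\delta}),$$
and $s^{k-3}G^s$ vanishes at $s=0$. Hence $G^s=O(s^{1-\delta})$ and $\partial_s^2V=O(s^{-\delta})$. The displayed equation is elliptic for $V$. Interior Schauder estimates, applied after subtracting an affine function, bound $s^\delta\nabla^2V$ in $C^{1,1/2}$. Integration bounds $\nabla V$ in $\mathcal A^1$. ∎

### 5.3 Translations as parameters

*Proof of Theorem 2.6 (2).* Choose $\chi(s,y)$, smooth up to $s=0$ and vanishing outside $H_{1/2}$, with $\chi(0,0)=1$. Near the origin of $\mathbb R^m\times\mathbf X$ define
$$\mathfrak F(a;V,W):=(\mathbf T,\mathbf N,b,P,R)\in\mathbf Y,$$
evaluated at the $\mathbb R^n$-valued centre $(c+V,\chi a)$ and at $U+W$.

By Proposition 5.1, $\nabla c\in\mathcal A^1$ and $U\in\mathcal A^2$. The components $\mathbf T,\mathbf N,P,R$ are superposition operators with real analytic functions, followed by integration over $S$ in the last two cases. They are therefore analytic. The component $b$ is a bounded quadratic map on $\mathcal A^2$: integration by parts on $S$ moves one $\omega$-derivative away from any factor which carries too many. Hence $\mathfrak F$ is analytic.

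By Proposition 5.1, $(\nabla c,U)\to(0,\phi)$ in $\mathcal A^1\times\mathcal A^2$ as $\rho\to0$, and $g$ tends to the Euclidean metric. Thus the derivative of $\mathfrak F$ in $(V,W)$ at the origin converges in operator norm to the model operator. By Proposition 5.3 it is bounded below for small $\rho$. Fix such a $\rho$.

Set $\Psi_a(s,y):=(s,y+\chi(s,y)a)$ and
$$(V_a,W_a):=(c\circ\Psi_a-c,\ U\circ\Psi_a-U).$$
These tend to zero in $\mathbf X$ as $a\to0$. Indeed, they do so in $C^\infty_{\rm loc}$, they satisfy the bounds of Proposition 5.1 uniformly, and $\alpha>1-\delta$.

The centre $(c+V_a,\chi a)$ defines the map $F\circ\Psi_a$, and $U+W_a=u\circ F\circ\Psi_a$. By Proposition 3.2 and $b(U)=0$,
$$\mathfrak F(a;V_a,W_a)=0.$$
By Lemma A.1, $a\mapsto(V_a,W_a)$ is analytic. In particular, so is
$$a\mapsto V_a(0,0)=c(0,a)-c(0,0).$$
Since $Z$ is the graph of $c(0,\cdot)$, this finishes the proof. ∎

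## A Analytic dependence without surjectivity

Proposition 5.3 provides only a lower bound, so Section 5.3 needs the following variant of the analytic implicit function theorem.

**Lemma A.1.** *Let $\mathbf X$ and $\mathbf Y$ be Banach spaces. Let $\mathfrak F$ be a real analytic map from a neighbourhood of $0\in\mathbb R^m\times\mathbf X$ to $\mathbf Y$ such that $L:=\partial_x\mathfrak F(0,0)$ satisfies $\|x\|\le C\|Lx\|$. If $\mathfrak F(a,x(a))=0$ and $x(a)\to x(0)=0$ as $a\to0$, then $x$ is real analytic near $0$.*

*Proof.* Write the equation as $Lx=G(a,x)$ with $G(0,0)=0$ and $\partial_xG(0,0)=0$. By the lower bound, small solutions are unique and $x(a)=O(|a|)$.

Suppose that $x(a)=x_j(a)+O(|a|^{j+1})$ for a polynomial $x_j$ of degree at most $j$. Then
$$Lx(a)=G(a,x_j(a))+O(|a|^{j+2})=q(a)+O(|a|^{j+2})$$
for a polynomial $q$ of degree at most $j+1$. The image of $L$ is closed. Projecting to $\mathbf Y/\operatorname{im}L$ shows that $q$ takes values in $\operatorname{im}L$. Hence $x_{j+1}:=L^{-1}q$ continues the induction.

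This produces a formal power series solution. Denote by $\hat G$ the scalar series formed from the norms of the multilinear Taylor coefficients of $G$. The formal solution is majorised by the solution $\xi(t)$ of $\xi=C\hat G(t,\xi)$, which is analytic by the scalar implicit function theorem. Therefore the formal solution converges. By uniqueness, its sum is $x(a)$. ∎
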